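\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\numberwithin{equation}{section}\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem*{prob}{Problem}
\newtheorem*{Structure}{Structure of the Paper}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\Euc}{\mathbb E}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\phi}{\varphi}

\begin{document}

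\title{Constant Curvature and the Laplace Spectrum in Dimension Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{58J50, 58J53, 53C20}
\keywords{Laplace spectrum, heat invariants, constant curvature, conformally flat manifolds}

\begin{abstract}
Berger and Tanno showed that constant sectional curvature can be read from the Laplace spectrum in dimension at most five. In dimension six, Tanno's argument of 1973 covers positive curvature and leaves the hyperbolic and flat cases open. We settle both: a closed Riemannian manifold isospectral to a six-manifold of constant curvature $K$ has constant curvature $K$. The proof writes the heat invariant $a_4$ of a conformally flat six-manifold of constant scalar curvature as the integral of an explicit symmetric polynomial in the Ricci eigenvalues. It also shows that the closed quotients of $\Sph^5\times\Euc$, $\Sph^4\times\Hyp^2$ and $\Sph^3\times\Hyp^3$ are determined up to local isometry by their spectra among all closed manifolds. Finally, we prove that six is the last dimension in which an argument of this kind can succeed. On every closed manifold of dimension at least seven, any finite number of heat invariants can be prescribed, subject only to the positivity of the volume.
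\end{abstract}

\maketitle

\section{\bf Introduction}

The eigenvalues of the Laplace operator of a closed Riemannian manifold, listed with multiplicity, form its \emph{spectrum}. Manifolds with the same spectrum are \emph{isospectral}, and a property is \emph{audible} if it passes from any manifold to all those isospectral to it. Dimension, volume and total scalar curvature are audible, while the isometry class in general is not. It is natural to ask whether the simplest local geometries, those of constant sectional curvature, can always be heard.

Berger \cite{Berger} proved that they can in dimensions two and three, and Tanno \cite{Tanno73} extended this through dimension five. The purpose of this article is to prove the same in dimension six, and to determine exactly how far their method reaches. Throughout, closed manifolds are connected, $\Sph^n_c$ and $\Hyp^n_{-c}$ are the simply-connected spaces of constant curvature $c>0$ and $-c$, the subscript is dropped when $c=1$, and $\Euc^n$ is Euclidean space. ``Conformally flat'' means locally conformally flat.

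\subsection{Spaces of Constant Curvature}
The results of Berger and Tanno rest on the \emph{heat invariants} $a_0,a_1,a_2,\dots$, a sequence of curvature integrals determined by the spectrum. Fix $a_0$ and $a_1$. In dimension at most five, $a_2$ then has a lower bound that is attained only in constant curvature. In dimension six the trace-free Ricci tensor drops out of $a_2$, and the bound is attained by every conformally flat metric of constant scalar curvature. Using Sakai's formula for $a_3$ \cite{Sakai}, Tanno \cite{Tanno73} showed that a manifold isospectral to a six-manifold of constant curvature $K$
\begin{itemize}
\item has constant curvature $K$, if $K>0$;
\item is flat or is covered by $\Sph^3_c\times\Hyp^3_{-c}$, if $K=0$;
\item is conformally flat with scalar curvature $30K$, if $K<0$.
\end{itemize}
The last two cases present different difficulties. A quotient of $\Sph^3_c\times\Hyp^3_{-c}$ shares \emph{all} of its heat invariants with a flat torus. And conformally flat metrics of constant negative scalar curvature are plentiful: they arise, for instance, from bending a hyperbolic manifold along a totally geodesic hypersurface \cite{JM}.

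In arbitrary dimension there are local results. Round spheres \cite{Tanno80}, flat metrics \cite{Kuwabara} and hyperbolic metrics \cite{Sharafutdinov} are recognized by their spectra among nearby metrics; see \cite{DDMO} for recent work in this direction. For the K\"ahler analogue, Liu and Xu \cite{LiuXu} have characterized complex projective space by its spectrum among K\"ahler manifolds. With no restriction on the competing manifold, however, the audibility of constant curvature has to our knowledge remained open beyond dimension five (cf. \cite[Section 1]{LSS}). We address the following questions.

\begin{prob}
Must a closed manifold isospectral to a hyperbolic six-manifold be hyperbolic? Must one isospectral to a flat six-manifold be flat? For which $n$ and $K$ do finitely many heat invariants detect that an $n$-manifold has constant curvature $K$?
\end{prob}

\subsection{On the audibility of six-dimensional space forms}
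Our main result answers the first two questions and treats three further geometries.

\begin{thm}\label{thm:Main}
Let $(M,g)$ be a closed Riemannian six-manifold, and let $(M',g')$ be any closed Riemannian manifold isospectral to it.
\begin{enumerate}
\item If $(M,g)$ has constant sectional curvature $K\in\R$, then so does $(M',g')$.
\item If the universal Riemannian cover of $(M,g)$ is $\Sph^5_c\times\Euc$, $\Sph^4_c\times\Hyp^2_{-c}$ or $\Sph^3_c\times\Hyp^3_{-c}$, then $(M',g')$ is locally isometric to $(M,g)$.
\end{enumerate}
When $(M,g)$ has non-zero scalar curvature, both conclusions hold for every closed six-manifold $(M',g')$ with $a_j(M',g')=a_j(M,g)$ for $0\le j\le4$.
\end{thm}

The strategy comes from Lin, Schmidt and Sutton \cite{LSS}. They express the heat invariants of a locally homogeneous three-manifold as symmetric functions of its Ricci eigenvalues, and they rule out competitors on the grounds that no admissible real eigenvalues produce the required values. On a conformally flat manifold, just as in dimension three, the Ricci tensor determines the full curvature tensor. Our competitor need not be locally homogeneous, but the Codazzi equation allows us to remove every derivative of curvature from $a_3$ and $a_4$. What remains are integrals of symmetric polynomials in the Ricci eigenvalues, and a suitable combination of them is a sum of squares.

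There are only finitely many closed hyperbolic $n$-manifolds of a given volume when $n\ge4$ \cite{Wang}, and only finitely many closed flat manifolds with a given spectrum \cite{Sunada}. Theorem~\ref{thm:Main} therefore has the following consequence.

\begin{cor}
Up to isometry, only finitely many closed Riemannian manifolds are isospectral to a given closed hyperbolic or flat six-manifold.
\end{cor}

\subsection{Can you hear constant curvature in higher dimensions?}
One might hope to gain further dimensions by computing further heat invariants. Our second theorem shows that this is impossible, even when the underlying manifold is fixed.

\begin{thm}\label{thm:Prescribe}
Let $M$ be a closed manifold of dimension $n\ge7$, let $k\ge1$, and let $A_0>0$ and $A_1,\dots,A_k$ be real numbers. Then $M$ carries a metric $g$ of non-constant sectional curvature with $a_j(M,g)=A_j$ for $0\le j\le k$.
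\end{thm}

In particular, for $n\ge7$ and every $k$, some non-round metric on $S^n$ has the same invariants $a_0,\dots,a_k$ as the round metric. Combining the two theorems with the results of Berger and Tanno, and with the example of $\Sph^3_c\times\Hyp^3_{-c}$, we obtain a complete answer to the third question.

\begin{cor}
Let $(M,g)$ be a closed manifold of dimension $n\ge2$ and constant curvature $K$. The following are equivalent.
\begin{enumerate}
\item For some $k$, every closed $n$-manifold that shares $a_0,\dots,a_k$ with $(M,g)$ has constant curvature $K$.
\item Either $n\le5$, or $n=6$ and $K\ne0$.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:Prescribe} does not produce isospectral metrics, and we do not resolve the following problem.

\begin{prob}
Does the full spectrum detect constant sectional curvature in dimension seven and higher?
\end{prob}

\begin{Structure}
Section~\ref{sec:Heat} reviews the heat invariants and the curvature of conformally flat six-manifolds. Its main result, Theorem~\ref{thm:Formula}, gives the symmetric polynomials mentioned above. In Section~\ref{sec:Audible} we apply these formulas, separate $\Euc^6$ from $\Sph^3_c\times\Hyp^3_{-c}$ by means of the heat trace at complex times, and prove Theorem~\ref{thm:Main}. Theorem~\ref{thm:Prescribe} is proved in Section~\ref{sec:Prescribe}.
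\end{Structure}

\section{\bf Heat Invariants and Conformally Flat Six-Manifolds}\label{sec:Heat}

General formulas for $a_4$ appear in \cite{ABO,Avramidi}, but we will not need them. We first show that only five unknown constants enter $a_4$ in our setting. We then find these constants from examples, following the method of \cite{Gilkey}.

\subsection{The heat invariants}
Let $\Delta\ge0$ be the Laplace operator of a closed $n$-manifold $(M,g)$. The heat invariants are defined by
$$\Tr e^{-t\Delta}\sim(4\pi t)^{-n/2}\sum_{j\ge0}a_j(M,g)\,t^j,\qquad t\searrow0.$$
We use the following standard facts \cite{Gilkey}. One has $a_j=\int_Mu_j$, where $u_j$ is a universal linear combination of complete contractions of tensors $\nabla^{m_1}R\otimes\dots\otimes\nabla^{m_r}R$ with $\sum(m_i+2)=2j$. Multiplying the metric by $\lambda^2$ multiplies $\int u_j$ by $\lambda^{n-2j}$. The expansion may be differentiated along smooth families of metrics. Finally,
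$$a_0=\vol(M,g),\quad a_1=\frac16\int_M\Scal,\quad a_2=\frac1{360}\int_M\big(2|R|^2-2|\Ric|^2+5\Scal^2\big).$$

\begin{lem}[Tanno \cite{Tanno73}]\label{lem:Tanno}
Suppose two closed six-manifolds have the same $a_0$, $a_1$ and $a_2$. If one is conformally flat with constant scalar curvature, then so is the other, with the same constant.
\end{lem}

\begin{proof}
In dimension six, $|R|^2=|W|^2+|\Ric|^2-\frac1{10}\Scal^2$, where $W$ is the Weyl tensor. Hence
\[a_2-\frac{12a_1^2}{25a_0}=\frac1{180}\int_M|W|^2+\frac1{75}\int_M\Big(\Scal-\frac{6a_1}{a_0}\Big)^2.\qedhere\]
\end{proof}

On a six-manifold we write $K$ for the function $\Scal/30$. It is convenient to work with the conformal Laplacian $L_g=\Delta+6K$, which satisfies $L_{wg}=w^{-2}L_gw$ for every positive function $w$. Define $b_j=b_j(M,g)$ by
$$\Tr e^{-tL_g}\sim(4\pi t)^{-3}\sum_{j\ge0}b_jt^j.$$
The structural facts above hold for the $b_j$ as well. When $K$ is constant,
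\begin{equation}\label{eq:ab}
\sum b_jt^j=e^{-6Kt}\sum a_jt^j.
\end{equation}

For a symmetric space $X$, let $Z_X(t)=\sum(a_j/a_0)t^j$, computed on any closed quotient. This formal series is multiplicative under Riemannian products. Recall Mulholland's expansion \cite{Mulholland} of $\sum 2re^{-tr^2}$, summed over $r=\frac12,\frac32,\dots$:
\begin{equation}\label{eq:F}
\begin{split}
F(t)&=\frac1t+\sum_{j\ge0}\frac{(1-2^{-2j-1})|\beta_{2j+2}|}{(j+1)!}\,t^j\\
&=\frac1t+\frac1{12}+\frac{7t}{480}+\frac{31t^2}{8064}+\frac{127t^3}{92160}+\cdots,
\end{split}
\end{equation}
where the $\beta_m$ are the Bernoulli numbers. Recall also that the heat kernels of $\Sph^3$ and $\Hyp^3$, as functions of the distance $r$, are respectively
\begin{equation}\label{eq:Kernels}
\frac{e^{t}}{(4\pi t)^{3/2}}\sum_{m\in\Z}\frac{r+2\pi m}{\sin r}\,e^{-(r+2\pi m)^2/4t},
\qquad
\frac{e^{-t}}{(4\pi t)^{3/2}}\,\frac r{\sinh r}\,e^{-r^2/4t}.
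\end{equation}

\begin{lem}\label{lem:Spheres}
We have $Z_{\Sph^3}=e^t$, $Z_{\Hyp^3}=e^{-t}$ and
\begin{gather*}
Z_{\Sph^4}=-e^{9t/4}\,t^2\big(F'+\tfrac14F\big),\qquad Z_{\Sph^5}=e^{4t}\big(1-\tfrac23t\big),\\
Z_{\Sph^6}=e^{6t}\big(1-t+\tfrac5{63}t^3+\tfrac{11}{315}t^4+\cdots\big).
\end{gather*}
\end{lem}

\begin{proof}
The first two formulas follow from \eqref{eq:Kernels}. The eigenvalues of $\Sph^n$ are $r^2-\rho^2$, where $\rho=\frac{n-1}2$ and $r=\rho,\rho+1,\dots$. For $n=4,5,6$ their multiplicities are proportional to
$$r(r^2-\tfrac14),\qquad r^2(r^2-1),\qquad r(r^2-\tfrac14)(r^2-\tfrac94).$$
Poisson summation gives $Z_{\Sph^5}$. Differentiating \eqref{eq:F} gives $Z_{\Sph^4}$ and
\begin{align*}
e^{-25t/4}Z_{\Sph^6}&=\tfrac12t^3\big(F''+\tfrac52F'+\tfrac9{16}F\big)\\
&=1-\tfrac54t+\tfrac9{32}t^2+\tfrac{367}{8064}t^3+\tfrac{11513}{645120}t^4+\cdots.
\end{align*}
Multiplying by $e^{t/4}$ finishes the proof.
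\end{proof}

\subsection{The geometry of conformally flat six-manifolds}
Let $(M,g)$ be a conformally flat six-manifold. Its Schouten tensor
$$A=\tfrac14(\Ric-3Kg),$$
which we view as an endomorphism, has trace $3K$. The curvature tensor is the Kulkarni--Nomizu product of $A$ and $g$. So if $e_1,\dots,e_6$ is an orthonormal eigenbasis of $A$ with eigenvalues $\alpha_1,\dots,\alpha_6$, the curvature operator is diagonal, with eigenvalue $\alpha_i+\alpha_j$ on $e_i\wedge e_j$. Moreover, $A$ satisfies the Codazzi equation; that is, $\nabla A$ is totally symmetric \cite[Chapters 1 and 16]{Besse}.

\begin{dfn}
We denote by $B$ and $D$ the trace-free parts of $A$ and $A^2$, respectively, and by $P_3$ the third elementary symmetric polynomial in $\alpha_1,\dots,\alpha_6$.
\end{dfn}

The curvature is constant precisely when $B=0$. From $A=\frac K2I+B$ we obtain $\langle B,D\rangle=\tr B^3+K|B|^2$ and
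\begin{equation}\label{eq:P3}
P_3=\tfrac52K^3-K|B|^2+\tfrac13\tr B^3=\tfrac52K^3+\tfrac13\langle B,D-4KB\rangle.
\end{equation}
When $M$ is closed, the Chern--Gauss--Bonnet theorem shows that $\int_MP_3$ is a universal multiple of $\chi(M)$; see \cite{Viaclovsky}.

Differentiate the Codazzi equation and commute derivatives. The resulting curvature term is diagonal, with entries $\sum_j(\alpha_i+\alpha_j)(\alpha_i-\alpha_j)=6\alpha_i^2-\tr A^2$. This gives the familiar identity
\begin{equation}\label{eq:Simons}
\nabla^k\nabla_kA=3\nabla^2K+6D.
\end{equation}
In particular, if $M$ is closed and $K$ is constant, then
\begin{equation}\label{eq:Bochner}
\int_M|\nabla A|^2=-6\int_M\langle B,D\rangle.
\end{equation}

For $0\le p\le6$ and $c>0$, let $X_p(c)=\Sph^p_c\times\Hyp^{6-p}_{-c}$, where a one-dimensional factor is a line. This space is conformally flat with $A=\frac c2\diag(I_p,-I_{6-p})$, so that $D=0$. We record the following values.
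\begin{equation}\label{eq:Table}
\begin{array}{c|cccc}
p&6&5&4&3\\\hline
K&c&2c/3&c/3&0\\
P_3&5c^3/2&0&-c^3/2&0
\end{array}
\end{equation}
For $p<3$ one has $K<0$.

\begin{lem}\label{lem:Symmetric}
If $M$ is closed, $K$ is constant and $D=0$, then the universal Riemannian cover of $(M,g)$ is $\Euc^6$ or some $X_p(c)$.
\end{lem}

\begin{proof}
By \eqref{eq:Bochner}, $A$ is parallel. Since $A^2$ is a multiple of the identity, either $A=0$ or the eigenvalues of $A$ lie in $\{\pm c/2\}$ for some $c>0$. In the second case the eigenbundles are parallel, and the de Rham theorem splits the cover into factors of constant curvature $c$ and $-c$.
\end{proof}

\subsection{Heat invariants of conformally flat six-manifolds}
In this subsection $K$ is allowed to vary unless we say otherwise.

\begin{dfn}
A functional on closed conformally flat six-manifolds is \emph{negligible} if it has the form $\int_M\langle dK,Y\rangle$, where the one-form $Y$ is a universal linear combination of contractions of products of $A$ and its covariant derivatives. We write $\equiv$ for equality modulo negligible functionals.
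\end{dfn}

Each product occurring in $Y$ has an odd number of indices, so it contains a derivative of $A$. Hence $Y$ vanishes on locally symmetric spaces.

\begin{prop}\label{prop:Structure}
There are universal constants $c_i$ and $d_i$ such that
\begin{align*}
b_3&\equiv\int_M\big(c_1K^3+c_2P_3+c_3|\nabla A|^2\big),\\
b_4&\equiv\int_M\big(d_1K^4+d_2KP_3+d_3K|\nabla A|^2+d_4|D|^2+d_5|B|^4\big).
\end{align*}
\end{prop}

\begin{proof}
Let $j\in\{3,4\}$. Since $R$ is linear in $A$, the integrand of $b_j$ is a combination of complete contractions of $\nabla^{m_1}A\otimes\dots\otimes\nabla^{m_r}A$ with $\sum(m_i+2)=2j$. Call such a contraction \emph{reducible} if, modulo a negligible functional, its integral is a combination of integrals of contractions with fewer derivatives. We claim that every contraction containing a derivative is reducible.

By the Codazzi equation and the Ricci identity, the indices of any factor may be permuted at the cost of terms with fewer derivatives. If two indices of a factor $\nabla^mA$ with $m\ge1$ are contracted with each other, we may therefore replace that factor by $3\nabla^mK$. Integrating by parts $m-1$ times then gives a negligible functional. So every contraction with a trace inside a differentiated factor is reducible.

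This proves the claim for $r=1$. For $r=2$ we may assume that the outermost derivative of one factor is contracted with an index of the other. One integration by parts then creates a trace inside a differentiated factor.

The only other case is $r=3$ and $j=4$, where there are two derivatives. After integrating by parts we are left with contractions of $A\otimes\nabla A\otimes\nabla A$. Those with no trace inside $\nabla A$ are $3K|\nabla A|^2$ and $\tr(A\,\nabla^kA\,\nabla_kA)$. The first is reducible by one more integration by parts. The second is reducible because
$$\nabla^k\nabla_k\tr A^3=3\tr(A^2\,\nabla^k\nabla_kA)+6\tr(A\,\nabla^kA\,\nabla_kA).$$
This proves the claim.

By induction, $b_j$ is congruent to the integral of a homogeneous symmetric polynomial of degree $j$ in $\alpha_1,\dots,\alpha_6$. In degree three, these polynomials are spanned by $K^3$, $K|B|^2$ and $\tr B^3$, and hence by $K^3$, $P_3$ and $\langle B,D\rangle$. In degree four, they are spanned by $K$ times these together with $|B|^4$ and $\tr B^4$, and the last may be replaced by $|D|^2$. Finally, \eqref{eq:Simons} gives $\int K^m|\nabla A|^2\equiv-6\int K^m\langle B,D\rangle$ for $m=0,1$.
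\end{proof}

Symmetric spaces give no information about $c_3$, $d_3$ and $d_4$, so we will deform them conformally. Fix a closed six-manifold $(M,g)$ and a real function $\phi\in C^\infty(M)$, and put $g_\epsilon=(1+\epsilon\phi)g$. A dot denotes $\partial_\epsilon$ at $\epsilon=0$, and $[\,\cdot\,]_2$ denotes the Taylor coefficient of $\epsilon^2$. The transformation law of the Schouten tensor gives
\begin{equation}\label{eq:Adot}
\dot A=-\tfrac12\nabla^2\phi-\phi A,\qquad \dot K=\tfrac16(\Delta-6K)\phi.
\end{equation}

\begin{lem}\label{lem:Variation}
Write $L=L_g$, and suppose that
$$G(t):=\int_0^1\Tr\big(\phi\,e^{-stL}\phi\,e^{-(1-s)tL}\big)\,ds\sim(4\pi t)^{-3}\sum_{j\ge0}G_jt^j.$$
Then $[b_3]_2=0$ and $[b_4]_2=G_4$.
\end{lem}

\begin{proof}
The operator $L_{g_\epsilon}$ is conjugate to $(1+\epsilon\phi)^{-1}L$. By Duhamel's formula,
$$\big[\Tr e^{-tL_{g_\epsilon}}\big]_2=-t\Tr(\phi^2Le^{-tL})+\frac{t^2}2\int_0^1\Tr\big(\phi Le^{-stL}\phi Le^{-(1-s)tL}\big)\,ds.$$
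Let $\lambda_a$ be the eigenvalues of $L$, let $\phi_{ab}$ be the matrix of $\phi$ in a real orthonormal eigenbasis, and put $h_{ab}(t)=t\int_0^1e^{-t(s\lambda_a+(1-s)\lambda_b)}ds$. The right side equals
$$\frac t2\sum_{a,b}\phi_{ab}^2\big(\lambda_a\lambda_bh_{ab}-\lambda_ae^{-t\lambda_a}-\lambda_be^{-t\lambda_b}\big)=\frac t2\sum_{a,b}\phi_{ab}^2\,h_{ab}''=\frac t2\,(tG)''.$$
Thus $(4\pi)^3(tG)''\sim2\sum_j[b_j]_2\,t^{j-4}$. Integrate twice and compare the coefficients of $t\log t$ and $t^2$.
\end{proof}

We can now prove the main result of this section. Its first formula is not new. It follows from Sakai's formula, and it reflects the conformal invariance of $b_3$ in dimension six \cite{BO,PR}.

\begin{thm}\label{thm:Formula}
Let $(M,g)$ be a closed conformally flat six-manifold with constant scalar curvature $30K$. Then
$$b_3=\frac2{63}\int_MP_3,\qquad b_4=\frac1{1575}\int_M\big(22KP_3+8|D|^2-18K\langle B,D\rangle\big).$$
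\end{thm}

\begin{proof}
We determine the constants of Proposition~\ref{prop:Structure} in three steps. Let $N$ be a closed hyperbolic three-manifold, and let $S^1=\R/2\pi\Z$.

\smallskip\noindent\textit{Step 1: Symmetric spaces.}
By Lemma~\ref{lem:Spheres} and \eqref{eq:ab}, we have $b_3=b_4=0$ on both $\Sph^3\times N$ and $S^1\times\Sph^5$. In view of \eqref{eq:Table}, the first space gives $d_5=0$, and the second then gives $c_1=d_1=0$. The sphere $\Sph^6$ gives $c_2=\frac2{63}$ and $d_2=\frac{22}{1575}$.

Now deform $\Sph^3\times N$ or $S^1\times\Sph^5$ as above, and let $K_0$ be the value of $K$ at $\epsilon=0$. The quantities $P_3$, $D$, $\nabla A$, $dK$ and $Y$ all vanish at $\epsilon=0$, and $\int P_3=0$ for every $\epsilon$. Hence
$$\Big[\int KP_3\Big]_2=\Big[\int(K-K_0)P_3\Big]_2=\int\dot K\dot P_3,\qquad\Big[\int\langle dK,Y\rangle\Big]_2=-\int\dot K\operatorname{div}\dot Y.$$
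With $\|\cdot\|$ denoting the $L^2$-norm, Lemma~\ref{lem:Variation} will therefore give
\begin{align}
0&=c_3\|(\nabla A)^{\textstyle\cdot}\|^2+\int\dot K\,\mathcal E_3\phi,\label{eq:Var3}\\
G_4&=d_3K_0\|(\nabla A)^{\textstyle\cdot}\|^2+d_4\|\dot D\|^2+\int\dot K\,\mathcal E_4\phi,\label{eq:Var4}
\end{align}
where $\mathcal E_3$ and $\mathcal E_4$ are linear differential operators that commute with all local isometries.

\smallskip\noindent\textit{Step 2: Deforming $\Sph^3\times N$.}
Here $K_0=0$ and $L=\Delta$. Let $\phi=\phi_1\phi_2$, where $\phi_1$ and $\phi_2$ are $L^2$-normalized eigenfunctions on $\Sph^3$ and $N$ with eigenvalues $\mu_1$ and $\mu_2$. Then $\dot K=\frac16(\mu_1+\mu_2)\phi$. An invariant differential operator on $\Sph^3\times\Hyp^3$ is a polynomial in the Laplacians of the two factors. So the last term of \eqref{eq:Var4} is a polynomial in $(\mu_1,\mu_2)$ divisible by $\mu_1+\mu_2$.

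Let $\nabla_1^2$ and $\nabla_2^2$ be the Hessians along the factors. By \eqref{eq:Adot},
$$A\dot A+\dot AA=\tfrac12\diag(-\nabla_1^2\phi,\nabla_2^2\phi)-\tfrac12\phi I,$$
and $\dot D$ is the trace-free part of this endomorphism. Bochner's formula gives
\begin{equation}\label{eq:Ddot}
\|\dot D\|^2=\tfrac14\Big((\mu_1^2-2\mu_1)+(\mu_2^2+2\mu_2)-\tfrac16(\mu_1-\mu_2)^2\Big).
\end{equation}

Next we compute $G_4$. On $\Sph^3$, the mean of an eigenfunction with eigenvalue $\mu=\nu^2-1$ over a sphere of radius $r$ is its value at the center times
$$\frac{\sin\nu r}{\nu\sin r}=\sum_{j\ge0}\psi_j(\mu)\,r^{2j}.$$
Put $T=s(1-s)t$. By \eqref{eq:Kernels}, up to an error that is $O(t^\infty)$ uniformly in $s$, the trace of $\phi_1e^{-st\Delta}\phi_1e^{-(1-s)t\Delta}$ on $\Sph^3$ is
$$\frac{e^t}{(4\pi t)^{3/2}}\int_0^1\frac{e^{-r^2/4T}}{(4\pi T)^{3/2}}\,\frac{\sin\nu r}{\nu\sin r}\,4\pi r^2\,dr\sim\frac{e^t}{(4\pi t)^{3/2}}\,\Psi_{\mu_1}(T),$$
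where $\nu^2=\mu_1+1$ and $\Psi_\mu(T)=\sum_j\frac{(2j+1)!}{j!}\psi_j(\mu)T^j$. Using
$$\frac r{\sin r}=1+\frac{r^2}6+\frac{7r^4}{360}+\frac{31r^6}{15120}+\frac{127r^8}{604800}+\cdots,$$
we find
\begin{align*}
\Psi_\mu(T)=1-\mu T&+\frac{\mu(3\mu-4)}6\,T^2-\frac{\mu(3\mu^2-12\mu+16)}{18}\,T^3\\
&+\frac{\mu(5\mu^3-40\mu^2+144\mu-192)}{120}\,T^4+\cdots.
\end{align*}
On $N$ the spherical mean is $\sinh\nu r/(\nu\sinh r)$ with $\mu_2=1-\nu^2$, and the same computation gives $e^{-t}(4\pi t)^{-3/2}\Psi_{-\mu_2}(-T)$. Since $\int_0^1s^4(1-s)^4ds=\frac1{630}$, the number $630\,G_4$ is the coefficient of $T^4$ in $\Psi_{\mu_1}(T)\Psi_{-\mu_2}(-T)$.

Both sides of \eqref{eq:Var4} are thus polynomials in $(\mu_1,\mu_2)$. They agree on a product of two infinite sets, so they agree identically, and we may set $\mu_1=-\mu_2=\mu$. The coefficient of $T^4$ in $\Psi_\mu(T)\Psi_\mu(-T)$ is $\frac{16}{15}\mu(\mu-3)$, and \eqref{eq:Ddot} becomes $\frac13\mu(\mu-3)$. Hence
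$$\frac1{630}\cdot\frac{16}{15}=\frac{d_4}3,\qquad\text{that is,}\qquad d_4=\frac8{1575}.$$

\smallskip\noindent\textit{Step 3: Deforming $S^1\times\Sph^5$.}
Here $K_0=\frac23$ and $L=\Delta+4$. Let $x$ be the coordinate on $S^1$, and let $\phi$ be an $L^2$-normalized multiple of $\cos2x$. Then $\dot K=0$ by \eqref{eq:Adot}.

The Schouten tensor of $g_\epsilon$ has an eigenvalue $\alpha_1$ along $S^1$ and an eigenvalue $\alpha_2$ along $\Sph^5$. At $\epsilon=0$,
$$\alpha_1=-\tfrac12,\qquad\alpha_2=\tfrac12,\qquad\dot\alpha_1=\tfrac52\phi,\qquad\dot\alpha_2=-\tfrac12\phi.$$
The isotropy group $O(5)$ forces the components of $\nabla A$ with an odd number of spherical indices to vanish. Since $\nabla A$ is totally symmetric, it follows that $|\nabla A|^2=|d\alpha_1|^2+15|d\alpha_2|^2$. Also $|D|^2=\frac56(\alpha_1^2-\alpha_2^2)^2$. Therefore
$$\|(\nabla A)^{\textstyle\cdot}\|^2=10\|d\phi\|^2=40,\qquad\|\dot D\|^2=\tfrac{10}3.$$
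The Gaussian heat kernel on the circle and Lemma~\ref{lem:Spheres} give
$$\sum_jG_jt^j=\big(1-\tfrac23t\big)\int_0^1e^{-4s(1-s)t}\,ds=\big(1-\tfrac23t\big)\sum_{j\ge0}\frac{j!\,(-4t)^j}{(2j+1)!},$$
so $G_4=\frac{16}{945}+\frac23\cdot\frac8{105}=\frac{64}{945}$. Now \eqref{eq:Var3} gives $c_3=0$, and \eqref{eq:Var4} reads
$$\frac{64}{945}=\frac{80}3\,d_3+\frac{10}3\cdot\frac8{1575},\qquad\text{that is,}\qquad d_3=\frac3{1575}.$$

Negligible functionals vanish when $K$ is constant, so the theorem follows from Proposition~\ref{prop:Structure} and \eqref{eq:Bochner}.
\end{proof}

\begin{rem}
The space $\Sph^4\times\Hyp^2$ was not used in the proof, and it provides a check. Multiplying $Z_{\Sph^4}$ by $Z_{\Hyp^2}=-te^{-t/4}F(-t)$ gives $b_3/b_0=-\frac1{63}$ and $b_4/b_0=-\frac{11}{4725}$. These are the values that Theorem~\ref{thm:Formula} predicts from $K=\frac13$, $P_3=-\frac12$ and $D=0$.
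\end{rem}

Combining Theorem~\ref{thm:Formula} with \eqref{eq:ab}, \eqref{eq:P3} and \eqref{eq:Bochner}, we obtain two convenient spectral invariants.

\begin{cor}\label{cor:Invariants}
Among closed conformally flat six-manifolds of constant scalar curvature, $a_0,\dots,a_4$ determine $K$, $\int_MP_3$ and the quantities
\begin{align*}
I_3(M,g)&=\int_M\big(\langle B,D\rangle-4K|B|^2\big),\\
I_4(M,g)&=\int_M\big(4|D|^2-9K\langle B,D\rangle\big)=\int_M\big(4|D|^2+\tfrac32K|\nabla A|^2\big).
\end{align*}
\end{cor}

\section{\bf Can You Hear Constant Curvature in Dimension Six?}\label{sec:Audible}

We prove Theorem~\ref{thm:Main} by treating the geometries in three groups.

\subsection{On the audibility of hyperbolic six-manifolds}
The following argument is insensitive to the sign of the curvature. The case $K>0$ is due to Tanno, who needed only $a_0,\dots,a_3$.

\begin{thm}\label{thm:Hyperbolic}
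Let $(M,g)$ and $(M',g')$ be closed six-manifolds with the same $a_0,\dots,a_4$. If $(M,g)$ has constant sectional curvature $K\ne0$, then so does $(M',g')$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:Tanno}, $(M',g')$ is conformally flat with scalar curvature $30K$. Both $B$ and $D$ vanish on $M$, so Corollary~\ref{cor:Invariants} gives $I_3(M',g')=I_4(M',g')=0$. On the other hand,
\begin{align*}
I_4(M',g')-23K\,I_3(M',g')&=\int_{M'}\big(4|D|^2-32K\langle B,D\rangle+92K^2|B|^2\big)\\
&=\int_{M'}\big(4|D-4KB|^2+28K^2|B|^2\big).
\end{align*}
Since $K\neq0$, we conclude that $B=0$ on $M'$.
\end{proof}

\subsection{On the audibility of conformally flat symmetric spaces}
When $K\ge0$, the invariant $I_4$ is already a sum of squares.

\begin{thm}\label{thm:Symmetric}
Let $(M,g)$ and $(M',g')$ be closed six-manifolds with the same $a_0,\dots,a_4$.
\begin{enumerate}
\item If $(M,g)$ is covered by $X_p(c)$ with $p\in\{4,5,6\}$, then so is $(M',g')$.
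\item If $(M,g)$ is covered by $\Euc^6$ or $X_3(c)$, then $(M',g')$ is covered by $\Euc^6$ or by $X_3(c')$ for some $c'>0$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma~\ref{lem:Tanno} and Corollary~\ref{cor:Invariants}, $(M',g')$ is conformally flat with the same constant $K\ge0$, and $I_4(M',g')=I_4(M,g)=0$. Thus $D=0$ on $M'$, and Lemma~\ref{lem:Symmetric} applies. If $K=0$ we obtain (2), which is Tanno's alternative. If $K>0$, then by \eqref{eq:Table} the sign of $\int P_3$ determines $p$, after which $K$ determines $c$.
\end{proof}

\subsection{On the audibility of flat six-manifolds}
By Lemma~\ref{lem:Spheres}, the manifolds in Theorem~\ref{thm:Symmetric}(2) have $a_j=0$ for every $j\ge1$. To tell them apart we use the spectral invariant
$$\Theta(z)=(\pi/z)^3\,\Tr e^{-\Delta/4z},$$
which is holomorphic for $\operatorname{Re}z>0$. For $\ell>0$ we set
$$\mathcal M(\ell)=\lim_{T\to\infty}\frac1{2T}\int_{-T}^Te^{\ell(1+iy)}\,\frac{\Theta(1+iy)}{1+iy}\,dy,$$
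provided that the limit exists.

\begin{prop}\label{prop:Theta}
For a closed flat six-manifold, $\mathcal M(\ell)=0$ for all $\ell$. For a closed manifold covered by $X_3(c)$, the limit $\mathcal M(\ell)$ exists and is real for all $\ell$, and the least $\ell$ with $\mathcal M(\ell)<0$ is $4\pi^2/c$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the deck group and $\mathcal F$ a bounded fundamental domain. In the flat case,
$$\Theta(z)=\sum_{\gamma\in\Gamma}\int_{\mathcal F}e^{-z|x-\gamma x|^2}dx.$$
So $|\Theta(1+iy)|\le\Theta(1)$, which proves the first statement.

For the second statement, put $\zeta=z/c$ and
$$\theta_\zeta(r)=\sum_{m\in\Z}(r+2\pi m)\,e^{-\zeta(r+2\pi m)^2},\qquad k_\zeta(r)=\frac{\theta_\zeta(r)}{\sin r}.$$
Every $\gamma\in\Gamma$ is a pair $(\gamma_1,\gamma_2)$ of isometries of the two factors. For $x=(x_1,x_2)$, let $r_\gamma(x)=d(x_1,\gamma_1x_1)$ and $\varrho_\gamma(x)=d(x_2,\gamma_2x_2)$, measured in the metrics of curvature $\pm1$. By \eqref{eq:Kernels} and analytic continuation,
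\begin{equation}\label{eq:Theta}
\frac{\Theta(z)}z=\sum_{\gamma\in\Gamma}\int_{\mathcal F}\frac{k_\zeta(r_\gamma)}z\,\frac{\varrho_\gamma}{\sinh\varrho_\gamma}\,e^{-\zeta\varrho_\gamma^2}\,dx.
\end{equation}

Let $z=1+iy$. On $[0,\pi]$ we have $|\theta_\zeta|\le C$ and $|\theta_\zeta'|\le C|z|$, and $\theta_\zeta$ vanishes at both endpoints. Hence $k_\zeta(r)/z$ is uniformly bounded, and it tends to zero as $|y|\to\infty$ if $0<r<\pi$. The number of $\gamma$ with $\inf_{\mathcal F}\varrho_\gamma\le R$ grows at most exponentially in $R$. So the series \eqref{eq:Theta} converges uniformly in $y$, and we may examine its terms one at a time as $|y|\to\infty$.

If $\gamma_1\ne\pm I$, then $0<r_\gamma<\pi$ almost everywhere, and the term tends to zero by dominated convergence.

If $\gamma_1=\pm I$ and $\gamma_2\ne1$, then $r_\gamma$ is constant. The function $\varrho_\gamma^2$ is real analytic on $\Hyp^3$, and it is unbounded because $\gamma_2$ moves some point at infinity. Its critical set therefore has measure zero, so it pushes the measure $(\varrho_\gamma/\sinh\varrho_\gamma)\,dx$ on $\mathcal F$ forward to an absolutely continuous measure on $\R$. The term tends to zero by the Riemann--Lebesgue lemma.

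This leaves the identity and possibly $(-I,1)$. Since $k_\zeta(0)=\theta_\zeta'(0)$ and $k_\zeta(\pi)=-\theta_\zeta'(\pi)$, we obtain
$$\frac{\Theta(z)}z=-\frac{4\pi^2\vol(\mathcal F)}c\sum_{m\ge1}\varepsilon_m\,m^2e^{-\pi^2m^2z/c}+o(1).$$
Here $\varepsilon_m=1$ for even $m$. For odd $m$, $\varepsilon_m=-1$ if $(-I,1)\in\Gamma$, and $\varepsilon_m=0$ otherwise. The number $\mathcal M(\ell)$ is the coefficient of $e^{-\ell z}$ on the right side, and the first negative coefficient occurs at $m=2$.
\end{proof}

\subsection{The proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Isospectral manifolds have the same dimension, the same heat invariants and the same function $\Theta$. If $(M,g)$ has non-zero scalar curvature, apply Theorem~\ref{thm:Hyperbolic} or Theorem~\ref{thm:Symmetric}(1). Otherwise, Theorem~\ref{thm:Symmetric}(2) shows that each of the two manifolds is covered by $\Euc^6$ or by some $X_3(c)$, and Proposition~\ref{prop:Theta} shows that the two covers are the same.
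\end{proof}

\section{\bf Prescribing Heat Invariants in Dimension Seven and Higher}\label{sec:Prescribe}

Fix $n\ge7$ and $k\ge1$. Let $\mathscr P$ be the set of smooth metrics on $\R^n$ that are Euclidean outside a compact set. For $h\in\mathscr P$ put
$$\mathbf a(h)=\Big(\int_{\R^n}u_1,\dots,\int_{\R^n}u_k\Big)\in\R^k,$$
and for a closed $n$-manifold $Y$ put $\mathbf a(Y)=(a_1(Y),\dots,a_k(Y))$. Multiplying a metric by $\lambda^2$ acts on these vectors by the matrix $\delta_\lambda=\diag(\lambda^{n-2},\dots,\lambda^{n-2k})$. Theorem~\ref{thm:Prescribe} is a consequence of the following proposition.

\begin{prop}\label{prop:Cube}
There are a cube $Q\subset\R^n$, a constant $C$ and a neighborhood $U$ of $0\in\R^k$ with the following property. Every $v\in U$ equals $\mathbf a(h)$ for some non-flat $h\in\mathscr P$ that is Euclidean outside a compact subset of the interior of $Q$ and satisfies $\vol(Q,h)\le C$.
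\end{prop}

We first deduce the theorem. Here and below we use the elementary fact that a product of spheres embeds in Euclidean space as a hypersurface.

\begin{proof}[Proof of Theorem~\ref{thm:Prescribe}]
Choose a metric $g_0$ on $M$ that contains a flat cube and, disjoint from it, a flat cylinder $T^{n-1}\times(0,\eta)$. After scaling we may assume that $\vol(M,g_0)<A_0/2$. After shrinking the cube we may assume that it is $\tau Q$, where $C\tau^n<A_0/2$.

Divide this cube into $m^n$ equal cubes, and replace each of them by a copy of $(Q,(\tau/m)^2h)$, with $h$ as in Proposition~\ref{prop:Cube}. The new metric $g_1$ has volume less than $A_0$, and
$$a_j(M,g_1)=a_j(M,g_0)+\tau^{n-2j}m^{2j}\,\mathbf a(h)_j,\qquad1\le j\le k.$$
For large $m$, the vector with entries $\tau^{2j-n}m^{-2j}(A_j-a_j(M,g_0))$ lies in $U$. So we can arrange that $a_j(M,g_1)=A_j$ for $1\le j\le k$.

Finally, lengthen the flat cylinder until the volume is $A_0$. This changes no other heat invariant. The resulting metric has both flat and non-flat regions, so its curvature is not constant.
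\end{proof}

To prove Proposition~\ref{prop:Cube}, we transplant the heat invariants of certain closed manifolds to $\R^n$.

\begin{lem}\label{lem:Transplant}
Let $\Omega\subset\R^n$ be a compact domain with smooth connected boundary, and let $f$ be a diffeomorphism of $\Omega$. Let $Y$ be the mapping torus of $f|_{\partial\Omega}$, equipped with any metric. Then there are metrics $h_0,h_1,\ldots\in\mathscr P$, all equal outside $\Omega$, such that
$$\mathbf a(h_m)=\mathbf a(h_0)+m\,\mathbf a(Y),\qquad\vol(\Omega,h_m)=\vol(\Omega,h_0)+m\vol(Y).$$
If $f$ is the identity and $Y=\partial\Omega\times S^1$ is a Riemannian product, then $m$ may be any non-negative real number.
\end{lem}

\begin{proof}
Identify a neighborhood of $\partial\Omega$ in $\R^n$ with a neighborhood of a fiber in $Y$. Choose $h_0\in\mathscr P$ that agrees with the metric of $Y$ near $\partial\Omega$. Cut $\R^n$ along $\partial\Omega$, cut $Y$ along the fiber, and insert $m$ copies of the latter end to end. This adds $m\,\mathbf a(Y)$ to $\mathbf a(h_0)$ and $m\vol(Y)$ to the volume.

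As a smooth manifold, the result is obtained by inserting a collar and regluing $\Omega$ by a power of $f|_{\partial\Omega}$. This map extends over $\Omega$, so the result is diffeomorphic to $\R^n$ by a map that is the identity outside $\Omega$. In the product case we may insert a cylinder of any length.
\end{proof}

The hypothesis $n\ge7$ enters in the next lemma.

\begin{lem}\label{lem:Signs}
There are manifolds $Y_+$ and $Y_-$ as in Lemma~\ref{lem:Transplant} with $a_j(Y_+)>0$ and $a_j(Y_-)<0$ for all $j\ge1$. Moreover, $Y_+$ is a Riemannian product $\partial\Omega\times S^1$.
\end{lem}

\begin{proof}
Let $Y_+=(\Sph^3\times T^{n-4})\times S^1$, with a flat metric on the torus. By Lemma~\ref{lem:Spheres}, $a_j(Y_+)=\vol(Y_+)/j!$.

For $Y_-$ we use two facts about three-manifolds. First, there is a handlebody $H\subset\R^3$ of genus at least two with a diffeomorphism $f_0$ whose restriction to $\partial H$ is pseudo-Anosov \cite{FL}. Second, by Thurston's theorem, the mapping torus of a pseudo-Anosov map of a closed surface admits a hyperbolic metric \cite{Otal}. Let $N$ be the mapping torus of $f_0|_{\partial H}$, with a metric of constant curvature $-9/4$.

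Since $S^4\times T^{n-7}$ embeds in $\R^{n-2}$ as a hypersurface, $\R^3\times S^4\times T^{n-7}$ embeds in $\R^n$ as an open set. So we may take $\Omega=H\times S^4\times T^{n-7}$ and $f=f_0\times\mathrm{id}$, which gives $Y_-=N\times\Sph^4\times T^{n-7}$. By Lemma~\ref{lem:Spheres},
$$\frac1{\vol(Y_-)}\sum_{j\ge0}a_j(Y_-)\,t^j=-t^2\big(F'+\tfrac14F\big)=1-\frac t4-\frac{17t^2}{480}-\cdots.$$
All coefficients in \eqref{eq:F} are positive, so every coefficient here after the first is negative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Cube}]
Let $\mathcal S=\mathbf a(\mathscr P)$. This set is invariant under every $\delta_\lambda$. It is also closed under addition, since perturbations of the Euclidean metric can be translated to have disjoint supports. By Lemmas~\ref{lem:Transplant} and~\ref{lem:Signs}, it contains a vector with all entries positive and a vector with all entries negative.

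We claim that the convex cone generated by $\mathcal S$ is $\R^k$. If not, there is $\xi\ne0$ with $\xi\cdot v\ge0$ for all $v\in\mathcal S$. Let $j$ be the largest index with $\xi_j\ne0$. Then
$$\xi_jv_j=\lim_{\lambda\to0}\lambda^{2j-n}\,\xi\cdot\delta_\lambda v\ge0\qquad\text{for all }v\in\mathcal S,$$
which is impossible because $v_j$ takes both signs. Hence finitely many elements of $\mathcal S$ generate $\R^k$ as a convex cone. Rounding coefficients to integers, we find $R>0$ such that every ball of radius $R$ in $\R^k$ meets $\mathcal S$.

Now let $h_m$, $m\ge0$, be the family that Lemma~\ref{lem:Transplant} associates with $Y_+$. No entry of $\mathbf a(Y_+)$ vanishes, so by Vandermonde's determinant the vectors $\delta_1\mathbf a(Y_+),\dots,\delta_k\mathbf a(Y_+)$ form a basis of $\R^k$. Therefore
$$\Phi(m_1,\dots,m_k)=\sum_{i=1}^k\delta_i\,\mathbf a(h_{m_i})$$
is an affine bijection from $(0,\infty)^k$ onto a translate of an open cone. Its image contains a ball of radius $R$. So there are $h_*\in\mathscr P$ and $\mathbf m_*\in(0,\infty)^k$ with $\mathbf a(h_*)+\Phi(\mathbf m_*)=0$.

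For $\mathbf m$ in a small neighborhood of $\mathbf m_*$, place $h_*$ and the rescaled metrics $h_{m_1},\dots,h_{m_k}$ side by side in a fixed cube $Q$. The resulting metrics are non-flat and have uniformly bounded volume on $Q$. Their vectors $\mathbf a(h_*)+\Phi(\mathbf m)$ fill a neighborhood of $0$.
\end{proof}

\end{document}
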